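# Twisted Brill–Noether divisors and the Kodaira dimension of moduli of Prym and level curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Prym moduli space $\mathcal R_{16}$ is of general type, which was the last open case in genus at least 13. More generally, the moduli space $\mathcal R_{g,\ell}$ of curves with a line bundle of order $\ell$ is of general type for all $g\ge 13$ and all $\ell\ge2$. If $\ell$ has a prime factor at least 5, this holds for all $g\ge 9$.

## 1. Introduction

Let $\mathcal R_{g,\ell}$ be the irreducible moduli space of pairs $(C,\eta)$, where $C$ is a smooth complex curve of genus $g$ and $\eta\in\operatorname{Pic}^0(C)$ has exact order $\ell$. Write $\mathcal R_g=\mathcal R_{g,2}$.

**Previous results.**

* $\mathcal R_g$ is of general type for $g=14$ and $g\ge17$ (Farkas–Ludwig [FL]), for $g=15$ (Bruns [B1]), and for $g=13$ (Farkas–Jensen–Payne [FJP1]). Genus 16 is recorded as open in [FJP1] and [FV1]: the argument of [FL] needs the Prym–Green conjecture, which appears to fail in that genus.
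* $\mathcal R_{g,3}$ is of general type for $g\ge12$ (Chiodo–Eisenbud–Farkas–Schreyer [CEFS]) and for $g=8$ (Bruns [B2]).
* $\mathcal M_g$, and hence every $\mathcal R_{g,\ell}$, is of general type for $g\ge22$ [HM, EH2, FJP2].

These results pass from a level to its multiples, because $\mathcal R_{g,\ell\ell'}$ is a finite cover of $\mathcal R_{g,\ell}$. For prime levels $\ell\ge5$ there is an additional obstacle. Chiodo and Farkas [CF] found new noncanonical singularities on the compactification, and left open whether pluricanonical forms extend over them.

**Main Theorem.** *The space $\mathcal R_{g,\ell}$ is of general type in each of the following cases:*

1. *$g\ge13$ and $\ell\ge2$;*
2. *$g=12$ and $\ell\ge3$;*
3. *$g\ge9$ and $\ell$ has a prime factor at least 5.*

In view of the results above, the theorem reduces to the following new cases:

$$\mathcal R_{16},\qquad \mathcal R_{12,4},\qquad \mathcal R_{g,\ell}\ \text{ for } 9\le g\le21 \text{ and every prime } \ell\ge5. \tag{1}$$

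By contrast, $\mathcal M_{16}$ and $\mathcal R_9$ are uniruled [FV2, FV1]. We do not decide whether $\mathcal R_{12}$ is of general type.

The proof uses the divisors where several translates of Brill–Noether varieties unexpectedly meet. We compute their classes in §2 and restrict them to torsion points in §3. In §4 we show that the resulting pluricanonical forms vanish enough along the boundary to extend to a resolution. The proof of (1) uses no computer calculation.

Throughout, $g\ge4$ and $n=g+1$. Divisor classes are taken on stacks, with rational coefficients.

## 2. Twisted Brill–Noether divisors

Let $\mathcal J\to\overline{\mathcal M}_g$ parametrize line bundles of degree zero on every component. It carries the $\mathbb Q$-line bundle $\theta=-\frac12\langle\xi,\xi\rangle$, defined by the Deligne pairing. This bundle is trivial along the zero section, satisfies $[N]^*\theta=N^2\theta$, and induces the principal polarization on smooth Jacobians.

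Fix $2\le m\le5$. Let $X$ be the $(m-1)$-fold fibre power of $\mathcal J$. Write its points as $(C;\xi_1,\dots,\xi_m)$ with $\xi_1=\mathcal O_C$, and let $\theta_{ij}$ be the pullback of $\theta$ by $\xi_i\otimes\xi_j^{-1}$.

Choose integers $k\ge0$ and $h_1,\dots,h_m\ge1$ such that

$$n_i:=h_i(h_i+k)\quad\text{satisfy}\quad n_1+\dots+n_m=n.$$

Let $Z\subset X$ be the closure of the locus where $C$ is smooth and some $L\in\operatorname{Pic}^{g-1-k}(C)$ has $h^0(L\otimes\xi_i)\ge h_i$ for all $i$. Put

$$S=\sum_i n_i(n_i-1),\qquad u=\frac{(n-1)S-nk^2}{(n-1)(n-2)(n-3)},\qquad v=1-\frac{S}{n(n-1)}.$$

Since $S\ge nk$ and $k\le n-1$, we have $u\ge0$.

**Theorem 2.1.** *There is an effective $\mathbb Q$-divisor on $X$, supported in $Z$, of class*

$$\Big(\big(6+\tfrac{12}n\big)u+6v\Big)\lambda-(u+v)\delta_0-\sum_{i\ge1}b_i\delta_i+\frac{12}{n(n-1)}\sum_{i<j}n_in_j\,\theta_{ij},$$

*where $b_i\ge(6-\frac{12}n)u$ for all $i\ge1$.*

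For $m=2$ and $h_1=h_2=1$, this is the universal difference variety, whose restriction to torsion points was studied in [FL, CEFS]. The proof needs three lemmas.

### 2.1. Two families that avoid $Z$

A *flag curve* is a stable $g$-pointed rational curve with a smooth elliptic tail attached at each marked point.

**Lemma 2.2.** *If $C$ is a flag curve and the $\xi_i$ are pairwise nonisomorphic on every tail, then $(C;\xi_1,\dots,\xi_m)\notin Z$.*

*Proof.* We use limit linear series [EH1]. Put $d=g-1-k$. A point of $Z$ gives, for each $i$, a limit $\mathfrak g^{h_i-1}_d$ on a semistable model of $C$. Its aspect on a tail $(E,p)$ has line bundle $L_E\otimes\xi_i|_E$, with $L_E$ independent of $i$. Call $E$ *special for $i$* if this bundle is $\mathcal O_E(dp)$.

The ramification-adjusted Brill–Noether number is nonnegative on rational components and on elliptic tails. It is at least 1 on a tail that is not special, since there all vanishing orders at $p$ are at most $d-1$. The sum of these numbers is at most $\rho(g,h_i-1,d)=g-n_i$. So at least $n_i$ tails are special for $i$.

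No tail is special for two indices. Hence $\sum n_i\le g$, a contradiction. ∎

The next proof adapts Lazarsfeld's argument [L].

**Lemma 2.3.** *There is a complete curve in $X\setminus Z$ on which $\lambda$, $\delta_0$, $\delta_i$ $(i\ge1)$ and $\theta_{ij}$ have degrees $n$, $6n+12$, $0$ and $2$ respectively.*

*Proof.* By [Mo, Cor. 2.9] there is a K3 surface $Y$ with Picard lattice $\mathbb ZH\oplus A_{m-1}(-2)$, where $H^2=2g-2$. There is no $(-2)$-class in $H^\perp$, so we may take $H$ ample. All $H$-degrees are multiples of $2g-2$. Thus all curves in $|H|$ are integral, and $H$ is very ample by [SD].

Choose $\xi_1=0,\xi_2,\dots,\xi_m\in H^\perp$ with $(\xi_i-\xi_j)^2=-4$ for $i\ne j$. A Lefschetz pencil in $|H|$ has $\lambda=g+1$ and $\delta_0=6g+18$ (see [FP, §2]). With the restrictions of the $\xi_i$, it gives a curve in $X$ with the stated degrees.

Suppose it meets $Z$. By properness of the compactified Jacobian, some $C\in|H|$ carries a rank one torsion-free sheaf $L$ with $\chi(L)=-k$ and $h_i':=h^0(L\otimes\xi_i)\ge h_i$. Let $F$ and $L'$ be the kernel and image of the evaluation map on $Y$,

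$$G:=\bigoplus_i H^0(L\otimes\xi_i)\otimes\xi_i^{-1}\longrightarrow L.$$

Then $F$ is locally free of degree $-(2g-2)$, and $\chi(L')=-k'$ with $k'\ge k$. Since $\operatorname{Hom}(\xi_i,\xi_j)=0$ for $i\ne j$, we have $\operatorname{Hom}(\xi_i^{-1},F)=0$ for all $i$.

The bundle $G$ is polystable of degree zero. If a nonzero subsheaf of $F$ had degree zero, its double dual would contain some $\xi_i^{-1}$, which is impossible. So every nonzero subsheaf of $F$ has degree at most $-(2g-2)$. Hence $F$ is stable and $\chi(F,F)\le2$.

On the other hand, $\chi(\xi_i,\xi_j)=0$ for $i\neq j$, so

$$\chi(F,F)=2\sum_i h_i'(h_i'+k')-(2g-2)\ge2n-(2g-2)=4.$$

This is a contradiction. ∎

### 2.2. A pushforward formula

Let $T$ parametrize smooth curves with a point $o$, a nonzero tangent vector at $o$, and a theta characteristic $\vartheta$. Let $f:\mathcal C\to T$ be the universal curve, $\omega$ its relative canonical class, and $\pi:J\to T$ its Jacobian. In $H^2(T,\mathbb Q)$ we have $\psi=0$ and $f_*\omega^2=12\lambda$. Also $\lambda\ne0$, because $\lambda$ and $\psi$ are independent on $\mathcal M_{g,1}$.

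Let $\mathcal P$ be the Poincaré bundle trivialized along $o$. Put $\mathcal L=\vartheta(-ko)\otimes\mathcal P$. We evaluate symmetric functions on $-Rf_*\mathcal L$, so that the power sums are $p_j=j!\operatorname{ch}_j(-Rf_*\mathcal L)$.

**Lemma 2.4.** *Let $\Phi$ be the Frobenius characteristic of a character $\chi$ of $S_n$. Let $\chi_1,\chi_3,\chi_{22}$ be the values of $\chi$ at the identity, a 3-cycle, and a product of two disjoint transpositions. Then*

$$\pi_*\Phi=\big(\tfrac12\chi_1-3\chi_3+\tfrac52\chi_{22}\big)\lambda.$$

*Proof.* Put $\mu=c_1(\mathcal P)$. Since $o^2=o\,\omega=o\,\mu=0$, Grothendieck–Riemann–Roch gives

$$\operatorname{ch}(-Rf_*\mathcal L)=k-f_*\Big(e^\mu\,\frac{\omega/2}{\sinh(\omega/2)}\Big).$$

We use the usual weight argument on abelian schemes. A class has *weight* $w$ if $[N]^*$ multiplies it by $N^w$. If it has codimension $c$, call $2c-w$ its *defect*. Only classes of weight $2g$ survive $\pi_*$. In codimension $n$, these are the classes of defect 2.

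The class $f_*(\mu^a\omega^{2b})$ has defect $a+4b-2$. Modulo terms of defect at least 3, therefore,

$$p_1=\theta+\tfrac12\lambda,\qquad p_2=-\tfrac13f_*\mu^3,\qquad p_3=-\tfrac14f_*\mu^4,\qquad p_j=0\quad(j\ge4).$$

Here $\theta$, $\lambda$, $f_*\mu^3$, $f_*\mu^4$ have defects $0,2,1,2$. So only $p_1^n$, $p_1^{n-3}p_3$ and $p_1^{n-4}p_2^2$ contribute.

Work over $\mathcal C\times_T\mathcal C$, with points $x_1,x_2$, diagonal $\Delta$, and subscripts denoting pullbacks. Set

$$P_{12}=P_{21}=\Delta-o_1-o_2,\qquad P_{ii}=-\omega_i-2o_i.$$

For integers $a_1,a_2$, translation by $\sum a_i(x_i-o)$ takes $\theta=-\frac12f_*\mu^2$ to $\theta-\sum a_i\mu_i-\frac12\sum_{i,j} a_ia_jP_{ij}$. By weights, $\pi_*e^\theta=1$. Hence

$$\pi_*\exp\Big(\theta-\sum_i a_i\mu_i\Big)=\exp\Big(\tfrac12\sum_{i,j} a_ia_jP_{ij}\Big).$$

Comparing coefficients gives

$$\pi_*(e^\theta\mu_1^4)=3P_{11}^2,\qquad \pi_*(e^\theta\mu_1^3\mu_2^3)=6P_{12}^3+9P_{11}P_{12}P_{22}.$$

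Since $P_{12}\,o_i=0$, each of $P_{11}^2$ (on $\mathcal C$), $P_{12}^3$ and $P_{11}P_{12}P_{22}$ pushes forward to $12\lambda$ on $T$. We obtain

$$\pi_*p_1^n=\tfrac12\,n!\,\lambda,\qquad \pi_*(p_1^{n-3}p_3)=-9(n-3)!\,\lambda,\qquad \pi_*(p_1^{n-4}p_2^2)=20(n-4)!\,\lambda.$$

The coefficients of these monomials in $\Phi$ are $\chi_1/n!$, $\chi_3/(3(n-3)!)$ and $\chi_{22}/(8(n-4)!)$. ∎

For example, $g=3$ and $\Phi=s_{(2,2)}$ give $9\lambda$, the class of the hyperelliptic divisor.

### 2.3. Proof of Theorem 2.1

**The divisor.** Let $X^\circ$ be the part of $X$ over $\mathcal M_g$. On $\operatorname{Pic}^{g-1-k}\times_{\mathcal M_g}X^\circ$, the condition $h^0(L\otimes\xi_i)\ge h_i$ is a degeneracy condition of expected codimension $n_i$. Locally over $X^\circ$ it is defined by the usual evaluation map of vector bundles $E_i\to F_i$.

Take the product of the localized Porteous classes [F, §14.4], which does not depend on the choice of Poincaré bundle, and push it forward to $X^\circ$. The result has codimension one and is supported in $Z$. Since $Z\neq X$ by Lemma 2.2, it is a well-defined divisor.

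This divisor is effective. To compute a multiplicity, restrict to a small disc meeting $Z$ transversally at one general point of the given component. Over this disc the common degeneracy locus lies in a single Picard variety. There $\bigoplus\mathcal Hom(E_i,F_i)$ is ample [ACGH, VII.2]. The multiplicity is the intersection number of an effective cone in this bundle with the zero section. It is nonnegative by the Fulton–Lazarsfeld theorem [F, Thm. 12.1].

Let $D$ be the closure of this divisor in $X$.

**The coefficients of $\theta_{ij}$.** The $i$-th Porteous class is the Schur function of a rectangle with $h_i$ columns and $h_i+k$ rows. Let $f_i$ be the degree of the corresponding character of $S_{n_i}$. The product $\Phi$ of these Schur functions corresponds to the induced character $\chi$ of $S_n$, of degree $\chi_1=n!\prod(f_i/n_i!)$.

On a fixed Jacobian the $i$-th class is $f_i\,\theta(L\otimes\xi_i)^{n_i}/n_i!$. For variables $y_i$ with sum $y$, completing the square gives

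$$\int_L\exp\Big(\sum_i y_i\,\theta(L\otimes\xi_i)\Big)=y^g\exp\Big(\frac1y\sum_{i<j}y_iy_j\theta_{ij}\Big).$$

Extracting the coefficient of $\prod y_i^{n_i}$, we find that $D$ has fibrewise numerical class $\frac{\chi_1}{n(n-1)}\sum_{i<j}n_in_j\theta_{ij}$.

The generic Jacobian has no rational point of infinite order, by the solution of Franchetta's conjecture [AC]. So on the generic fibre this numerical equivalence is a $\mathbb Q$-linear equivalence. The fibres of $X\to\overline{\mathcal M}_g$ are smooth and connected. Hence, for some rational numbers $a_0$ and $b_i$,

$$\frac{12}{\chi_1}D\equiv a_0\lambda-\sum_{i\ge0}b_i\delta_i+\sum_{i<j}N_{ij}\theta_{ij},\qquad N_{ij}=\frac{12\,n_in_j}{n(n-1)}.$$

Note that $\sum_{i<j}N_{ij}=6v$.

**The coefficient of $\lambda$.** Restricting to the zero section and pulling back to $T$ gives $a_0\lambda=12\pi_*\Phi/\chi_1$.

Write $(N)_j=N(N-1)\cdots(N-j+1)$. For a partition of $N$, let $C_1$ and $C_2$ be the sums of the contents and of the squared contents of its boxes. The classical formulas for the normalized character $\hat\chi$ (the character divided by its degree) are

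$$(N)_2\hat\chi_2=2C_1,\qquad (N)_3\hat\chi_3=3C_2-\tfrac32(N)_2,\qquad (N)_4\hat\chi_{22}=4C_1^2-12C_2+4(N)_2.$$

For our rectangles, $N=n_i$, $C_1=-Nk/2$ and $C_2=Nk^2/3+(N)_2/6$. The three expressions become

$$-Nk,\qquad Nk^2-(N)_2,\qquad N(N-4)k^2+2(N)_2.$$

Under induction these expressions add, except that the third acquires the cross terms $\sum_{i\ne j}n_in_jk^2$. So the induced character satisfies

$$(n)_3\hat\chi_3=nk^2-S,\qquad (n)_4\hat\chi_{22}=n(n-4)k^2+2S.$$

Lemma 2.4 now gives

$$a_0=6+\frac{12(3n-4)S-6n(n+2)k^2}{(n)_4}=\big(6+\tfrac{12}n\big)u+6v.$$

**The boundary coefficients.** Lemma 2.3 gives $na_0-(6n+12)b_0+12v=0$. Hence $b_0=u+v$.

Next take a flag curve as in Lemma 2.2. Replace one tail by a general pencil of plane cubics with base points $q_1,\dots,q_9$, attached at $q_1$, and put $\xi_i=\mathcal O(q_i-q_1)$ on it. This family has $\lambda=1$, $\delta_0=12$, $\delta_1=-1$, $\delta_i=0$ for $i>1$, and $\theta_{ij}=1$. It is not contained in $Z$, by Lemma 2.2. Therefore

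$$b_1\ge12b_0-a_0-6v=\big(6-\tfrac{12}n\big)u.$$

Finally, fix the tails and their bundles and vary the rational spine. This gives a map $\overline{\mathcal M}_{0,g}\to X\setminus Z$ on which $\lambda$, $\delta_0$ and the $\theta_{ij}$ vanish. So $\sum_{i\ge1} b_i\delta_i$ pulls back to zero. By [EH2, §3], this forces $b_i=\frac{i(g-i)}{g-1}b_1\ge b_1$. ∎

## 3. Restriction to torsion points

Let $\overline{\mathcal R}_{g,\ell}$ be the normalization of $\overline{\mathcal M}_g$ in $\mathcal R_{g,\ell}$. Regard $\eta$ as a character $H_1(C,\mathbb Z)\to\mathbb Q/\mathbb Z$.

A boundary divisor is *separating* or *nonseparating* according to its node. Its *index* is $x=\eta(\gamma)$, where $\gamma$ is the vanishing cycle. The index is defined up to sign, and is zero for separating nodes.

A *form of weight $a\in\mathbb Q$* is a nonzero section of $\lambda^{\otimes Ma}$ on $\mathcal R_{g,\ell}$, for some sufficiently divisible $M$. Its *order* $\beta$ along a boundary divisor is its vanishing order divided by $M$. Vanishing orders are normalized so that the smoothing parameter $t$ of the node on $\overline{\mathcal M}_g$ has order 1.

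**Proposition 3.1.** *With the data of §2, suppose $m\le\ell$. There is a form of weight $(6+\frac{12}n)u+6v$ whose order is at least $(6-\frac{12}n)u$ on separating divisors and at least $u+v-\varepsilon(x)$ on nonseparating divisors of index $x$. Here*

$$\varepsilon(x)=\frac6{n(n-1)}\sum_{i<j}n_in_j\,\{(j-i)x\}\big(1-\{(j-i)x\}\big),$$

*and braces denote fractional parts. Moreover, $\varepsilon(x)\le n/(2g)$ for all $x$.*

*Proof.* Map $\mathcal R_{g,\ell}$ to $X$ by $\xi_i=\eta^{i-1}$. This map extends over curves of compact type. Its image is not contained in $Z$: apply Lemma 2.2 with $\eta$ of order $\ell$ on every tail.

The isomorphism $[\ell]^*\theta=\ell^2\theta$ canonically trivializes the pullback of each $\theta_{ij}$, including over curves of compact type. So the equation $F$ of the divisor in Theorem 2.1 pulls back to a form of the stated weight, with the stated orders on separating divisors.

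Now take a disc with parameter $t$, transverse to $\Delta_0$ at a general point. We use the standard analytic description of a rank one degeneration [Mu, §1]. The period matrix is $\tau=\frac{\log t}{2\pi i}E_{gg}$ plus a holomorphic matrix. Trivialize $\lambda$ and $\mathcal O(\delta_0)$ on the disc. The term $-(u+v)\delta_0$ contributes $u+v$ to the order, and we must show that the remaining contribution is at least $-\varepsilon(x)$.

After taking a power, which we suppress in the notation, $F$ is a theta function of $z_2,\dots,z_m\in\mathbb C^g$, with $z_1=0$. It is holomorphic, including at $t=0$, as a function of $t$, the first $g-1$ coordinates of each $z_i$, and $w_i=e^{2\pi i z_{i,g}}\in\mathbb C^*$. Put

$$Q(y)=\tfrac12\sum_{i<j}N_{ij}(y_i-y_j)^2.$$

Let $K$ be a compact set of values of the first $g-1$ coordinates. Let $\Psi_t(y)$ be the logarithm of the maximum of $|F|$ over $K$ and over the torus $\log|w_i|=y_i$. By Hadamard's three-circles theorem, $\Psi_t$ is convex. For an integer vector $\nu$ with $\nu_1=0$, the functional equation for $z_i\mapsto z_i+\nu_i\tau e_g$ gives

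$$\Psi_t\big(\nu\log|t|+O(1)\big)\le-Q(\nu)\log|t|+O(1)\qquad(t\to0).$$

Our torsion section has the form $z_i=\tau p_i+q_i$ with $p_i,q_i\in\mathbb Q^g$. We may take the last coordinate of $p_i$ to be $x_i=(i-1)x$. As for theta constants with characteristics, the value of $F$ in the canonical trivialization is, up to a constant,

$$\exp\Big(\pi i\sum_{i<j}N_{ij}(p_i-p_j)^{\mathsf T}\tau(p_i-p_j)\Big)F(z).$$

The exponential factor has order $Q(x_1,\dots,x_m)$.

Put $\nu_i(r)=\lfloor x_i+r\rfloor$ for $0\le r<1$. The average of $\nu(r)$ is $(x_1,\dots,x_m)$. By convexity, the remaining contribution to the order is at least

$$Q(x_1,\dots,x_m)-\int_0^1Q(\nu(r))\,dr.$$

The difference $\nu_j-\nu_i$ takes at most two consecutive integer values and has mean $x_j-x_i$. Its variance is therefore $\{x_j-x_i\}(1-\{x_j-x_i\})$. So the last display equals $-\varepsilon(x)$.

For the final bound, note that the function

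$$B_2(y)=\tfrac16-\{y\}(1-\{y\})=\sum_{r\ge1}\frac{\cos2\pi ry}{\pi^2r^2}$$

is positive definite. Thus $\sum_{i,j}n_in_jB_2(x_i-x_j)\ge0$, which is equivalent to $\varepsilon(x)\le n/(2g)$. ∎

As a check, take $g=2k+1$, $m=2$ and $h_1=h_2=1$. After division by $u+v$, the weight is $6+2/k$ and the bound on the order is $1-(2-1/k)x(1-x)$ for $0\le x<1$. This agrees with the class of the divisor $\overline{\mathcal U}_{g,\ell}$ computed with syzygies in [CEFS].

## 4. A criterion for general type

**Proposition 4.1.** *Let $\ell$ be $2$, $4$, or a prime at least $5$. Suppose there is a form of weight $a<13$ with $\beta\ge3$ on separating divisors and, on nonseparating divisors,*

$$\beta\ge2\ \text{ if }x=0,\qquad \beta\ge\tfrac32\ \text{ if }x=\tfrac12,\qquad \beta\ge\tfrac54\ \text{ otherwise}.$$

*Then $\mathcal R_{g,\ell}$ is of general type.*

The proof uses a logarithmic form of the Reid–Tai argument. The *age* of a finite order linear map with eigenvalues $e^{2\pi i\alpha_j}$, $0\le\alpha_j<1$, is $\sum\alpha_j$. We use three published results.

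* **(E)** For $g\geq 4$ and $\ell=2,4$, pluricanonical forms on the smooth locus of the coarse space of $\overline{\mathcal R}_{g,\ell}$ extend to any resolution ([FL, Thm. 6.1], [CF]).
* **(HM1)** An automorphism of a smooth curve of genus at least 2 with age less than 1 on $H^0(K^2)$ has order at most 2 [HM, §2].
* **(HM2)** A nontrivial automorphism of a stable curve of genus at least 4 with age less than 1 on the deformation space is the identity outside one elliptic tail, possibly nodal [HM, Thm. 2].

### 4.1. Automorphisms of small logarithmic age

Let $C_0$ be a stable curve. Mark the branches of the nodes on the components $C_v$ of its normalization. Put $Q_v=H^0(C_v,K^2(\text{marked points}))$. The logarithmic cotangent space of $\operatorname{Def}(C_0)$ at the origin is

$$\mathbb C^{\{\text{nodes}\}}\oplus\bigoplus_vQ_v,$$

where automorphisms act on the first summand by permutation. Write $\operatorname{lage}(\sigma)$ for the age of an automorphism $\sigma$ on this space.

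**Lemma 4.2.** *Suppose $\operatorname{lage}(\sigma)<1$. Let $\Gamma$ be a nonempty set of nodes such that:*

* *every component meeting $\Gamma$ carries at least two branches of nodes in $\Gamma$;*
* *any power of $\sigma$ that fixes a node of $\Gamma$ fixes both its branches.*

*Then the order of $\sigma$ has no prime factor at least $5$. Moreover, there is $q\in\{1,2,4\}$ such that $\sigma^q$ is the identity on every component meeting $\Gamma$, and $\operatorname{lage}(\sigma)\ge1-1/q$.*

*Proof.* A cycle of $j$ summands, each of dimension $d$, contributes at least $d(j-1)/2$ to the age. So $\sigma$ either fixes all nodes or exchanges exactly one pair. In particular $\sigma^4$ fixes all branches, and is the identity on rational components. Components of genus at least 2 are preserved by $\sigma$, and $\sigma^2$ is the identity on them by (HM1). On genus one components $\sigma^4$ has a fixed point. Thus $\sigma^{48}=1$, which proves the first assertion.

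We next prove the following.

(∗) *If $\sigma$ preserves $C_v$, has order $r>1$ on it, and fixes two marked points, then $r\in\{2,4\}$ and $Q_v$ contributes at least $1-1/r$.*

The bundle $K^2(\text{marked points})$ is globally generated in this situation. Taking the polar part at a fixed marked point shows that a primitive $r$-th root of unity $\zeta$ is an eigenvalue on $Q_v$. This settles $r=2$.

If $r>2$, the genus is 0 or 1. In genus 1, two fixed points force $r\in\{3,4\}$, and $dz^2$ has eigenvalue $\zeta^2$. In genus 0, there is a free orbit of marked points, so $r=4$. Writing this orbit as $z^4=c$, the form $dz^2/(z^4-c)$ has eigenvalue $\zeta^2$. The two eigenvalues contribute 1 if $r=3$, which is excluded, and at least $3/4$ if $r=4$. This proves (∗).

*Case 1: $\sigma$ fixes all nodes.* By (∗), $\sigma$ is nontrivial on at most one component meeting $\Gamma$. Take $q$ to be its order there, or $q=1$ if there is no such component.

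*Case 2: $\sigma$ exchanges two nodes.* These nodes contribute $1/2$, so the $Q_v$ together contribute less than $1/2$. We claim that $q=2$ works. Let $C_v$ meet $\Gamma$. Then $\sigma^2$ fixes at least two of its marked points.

If $\sigma$ moves $C_v$, then $Q_v=0$. So $C_v$ is a three-pointed line, and $\sigma^2$ is the identity on it.

Suppose instead that $\sigma$ preserves $C_v$ and has order $r>2$ on it. In genus 0, the maps $\sigma$ and $\sigma^2$ have the same fixed points, and (∗) gives a contribution of at least $3/4$. In genus 1, $\sigma$ is not a translation, so $r\in\{3,4,6\}$. If $r=4$, then $dz^2$ contributes $1/2$. Otherwise $dz^2$ contributes at least $1/3$. The polar part then gives a further nontrivial eigenvalue of $\sigma^2$, hence of $\sigma$, which contributes at least $1/6$. Each case contradicts the bound on the $Q_v$. ∎

### 4.2. Proof of Proposition 4.1

The logarithmic canonical class of the stack $\overline{\mathcal M}_g$ is $13\lambda-\delta$. Multiply a power of the given form by sections of $M(13-a)\lambda$ on $\overline{\mathcal M}_g$. Since $\lambda$ is big, this gives spaces of $M$-canonical forms on $\mathcal R_{g,\ell}$ whose dimensions grow like $M^{3g-3}$. It suffices to show that they are regular on a smooth projective model.

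Near a stable curve, let $t_e$ be the node parameters and $\Omega$ a generating logarithmic volume form. Each of our forms is locally

$$G\cdot\Big(\prod_et_e^{\,\beta_e-1}\,\Omega\Big)^{M}. \tag{2}$$

Here $\beta_e$ is the order on the boundary divisor corresponding to $e$, and $G$ is holomorphic in the $t_e^{1/\ell}$ and the remaining coordinates.

**Levels 2 and 4.** At a general point of a nonseparating divisor whose index has order $r$, a local equation on the coarse space is $t^{1/r}$. For a separating divisor it is $t$ or $t^2$. Thus (2) is regular in codimension one if $r(\beta-1)\ge1$ in the first case and $(\beta-1)/2\ge1$ in the second. These are our hypotheses. Smooth curves with automorphisms have codimension at least 2, so (E) finishes the proof.

From now on $\ell\ge5$ is prime.

**Step 1: elliptic tails.** Consider a boundary divisor whose general curve has an elliptic tail on which $\eta$ is trivial. It is swept out by curves obtained by varying the tail in a pencil of plane cubics. Along these curves $\overline{\mathcal R}_{g,\ell}\to\overline{\mathcal M}_g$ is étale, and the twelve nonseparating nodes have index zero. A general such curve meets the closure of the interior zero divisor of our form nonnegatively. Hence on this boundary divisor

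$$\beta\ge24-a>11. \tag{3}$$

**Step 2: the inequality to be proved.** Take a smooth projective model mapping to the coarse space of $\overline{\mathcal R}_{g,\ell}$. Near a general point of a prime divisor, choose coordinates $(z,y)$ in which the divisor is $z=0$. Let $C_0$ be the stable curve at this point.

After substituting $z=s^h$, the moduli map lifts to a map $\varphi$ into $\operatorname{Def}(C_0)$ with

$$\varphi(e^{2\pi i/h}s,y)=\sigma\,\varphi(s,y),$$

where $\sigma\in\operatorname{Aut}(C_0)$ has order $h$. Define $\rho_e\in\frac1h\mathbb Z_{>0}$ and $A\in\mathbb Q$ by

$$\varphi^*t_e=z^{\rho_e}\cdot\text{unit},\qquad \varphi^*\Omega=z^A\cdot\text{unit}\cdot\frac{dz}z\wedge dy.$$

By (2), it suffices to prove

$$A+\sum_e(\beta_e-1)\rho_e\ge1. \tag{4}$$

A logarithmic one-form with eigenvalue $e^{2\pi i\alpha}$, $0\le\alpha<1$, pulls back to $z^\alpha$ times a logarithmic one-form. Applying this to an eigenbasis of logarithmic forms, and then to one of holomorphic forms, gives

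$$A\ge\operatorname{lage}(\sigma)\ge0,\qquad A+\sum_e\rho_e\ge\operatorname{age}\big(\sigma\mid\operatorname{Def}(C_0)\big). \tag{5}$$

Let $x_e=\eta(\gamma_e)$ be the indices of the oriented nodes, viewed in $\mathbb Z/\ell$. The monodromy $\mathsf T$ around $z=0$ fixes $\eta$.

**Step 3: all $x_e$ vanish.** Then all $\beta_e\ge2$. If $\sigma=1$, the form $\varphi^*(\prod t_e\,\Omega)$ is holomorphic in $(z,y)$. So $A+\sum\rho_e\ge1$, and (4) holds. If $\sigma$ has age at least 1, then (4) follows from (5).

Otherwise, by (HM2), $\sigma$ acts only on an elliptic tail, and $h\le6$. On the rank two homology belonging to the tail, $\mathsf T$ either has order $2$, $3$, $4$ or $6$, or is minus a unipotent matrix. There $\det(1-\mathsf T)\in\{1,2,3,4\}$, which is prime to $\ell$. So $\eta$ is trivial on the tail. By (3), the attaching node alone contributes more than $10/6$ to (4).

**Step 4: some $x_e$ is nonzero.** Let $\Gamma$ be the subgraph of the dual graph formed by the edges with $x_e\ne0$. By (5), we may assume $\operatorname{lage}(\sigma)<1$.

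The vanishing cycles around each component sum to zero. So, as in [CF], $x$ is a nonzero element of $H_1(\Gamma,\mathbb Z/\ell)$. It is $\sigma$-invariant, and $x_e\ne-x_e$ on $\Gamma$. Thus $\Gamma$ satisfies both hypotheses of Lemma 4.2. The lemma shows that $\ell\nmid h$, and it gives $q\in\{1,2,4\}$ such that $\sigma^q$ fixes $t_e$ for all $e\in\Gamma$ and $\operatorname{lage}(\sigma)\ge 1-1/q$. Consequently

$$A\ge1-\frac1q,\qquad q\rho_e\in\mathbb Z\quad(e\in\Gamma).$$

Now $\mathsf T^h$ is the product of the $h\rho_e$-th powers of the Dehn twists about the $\gamma_e$, and it fixes $\eta$. The Picard–Lefschetz formula gives $\sum_e h\rho_e\,x_ec_e=0$ in $\mathbb Z/\ell$ for every $c\in H_1(\Gamma,\mathbb Z)$. Since $\ell\nmid h$, the integral bilinear form $\sum_e q\rho_e\,c_ec'_e$ on $H_1(\Gamma,\mathbb Z)$ is degenerate modulo $\ell$.

By Kirchhoff's theorem, its determinant counts the maximal spanning forests of the graph obtained by dividing each $e\in\Gamma$ into $q\rho_e$ edges. This count is therefore at least $\ell\ge5$. A graph with at most three edges has at most three maximal spanning forests. Hence $\sum_{e\in\Gamma}q\rho_e\ge4$, and

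$$A+\sum_e(\beta_e-1)\rho_e\ \ge\ 1-\frac1q+\frac14\cdot\frac4q=1.$$

This proves (4). ∎

## 5. Proof of the Main Theorem

We use the following effective $\mathbb Q$-divisors $s\lambda-\delta_0-\sum_{i\ge1}c_i\delta_i$ on $\overline{\mathcal M}_g$. Each has $c_i\ge12-s$ for all $i\geq1$.

* For odd $g$, the Brill–Noether divisor, with $s=6+12/n$ [EH2, Thm. 1].
* For $g=2d-2\ge12$, the Petri divisor, with $s=(6d^2+d-6)/(d(d-1))$ [EH2, Thm. 2].
* For $g=10$, the divisor of curves on K3 surfaces, with $s=7$ [FP].

Choose a rational number $B\ge u+v$ and put $c=B-u-v$. Multiply the form of Proposition 3.1 by the $c$-th power of the equation of this divisor, and raise the product to the power $2/B$. The resulting form has weight

$$a=12+\frac2B\Big(\frac{12u}n+(s-6)c\Big).$$

Its order on nonseparating divisors is at least $2-2\varepsilon(x)/B$. On separating divisors it is at least

$$\frac2B\Big(\big(6-\tfrac{12}n\big)u+(12-s)c\Big)=24-a-\frac{12v}B.$$

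Since $\varepsilon(0)=0$ and $\varepsilon(x)\le n/(2g)$, Proposition 4.1 applies provided that:

* **(a)** $a<13$ and $v/B\le2/3$;
* **(b)** $B\ge4\varepsilon(1/2)$, if $\ell\in\{2,4\}$;
* **(c)** $B\ge4n/(3g)$, if $\ell>2$.

**Five individual cases.** In the table, $p$ denotes any prime at least 5.

| $g$ | $\ell$ | $k$ | $(n_i)$ | $u$ | $v$ | $B$ | $c$ | $s$ | $13-a$ |
|---|---|---|---|---|---|---|---|---|---|
| 16 | 2 | 4 | (12,5) | 9/14 | 15/34 | 45/34 | 57/238 | 163/24 | 1/36 |
| 12 | 4 or $p$ | 0 | (4,4,4,1) | 18/55 | 10/13 | 20/13 | 316/715 | 295/42 | 2/105 |
| 11 | $p$ | 2 | (3,3,3,3) | 12/55 | 9/11 | 16/11 | 23/55 | 7 | 1/8 |
| 10 | $p$ | 0 | (4,4,1,1,1) | 1/3 | 43/55 | 22/15 | 58/165 | 7 | 3/121 |
| 9 | $p$ | 1 | (2,2,2,2,2) | 10/63 | 8/9 | 40/27 | 82/189 | 36/5 | 1/25 |

In every row $m\le\ell$, $a<13$ and $v/B\le3/5$, so (a) holds. In the first two rows $\varepsilon(1/2)$ equals $45/136$ and $5/13$ respectively, so (b) holds with equality. Condition (c) holds in the last four rows.

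The first row proves that $\mathcal R_{16}$ is of general type. The new divisor used there is supported on the Prym curves $(C,\eta)$ having a line bundle $L$ of degree 11 with $h^0(L)\ge2$ and $h^0(L\otimes\eta)\ge1$.

**The range $13\le g\le21$, with $\ell\ge5$ prime.** Take $B=4n/(3g)$ and the following data.

| $g$ | $k$ | $(n_i)$ |
|---|---|---|
| 13 | 1 | (6,2,2,2,2) |
| 14 | 2 | (3,3,3,3,3) |
| 15 | 0 | (4,4,4,4) |
| 16 | 0 | (4,4,4,4,1) |
| 17 | 1 | (6,6,2,2,2) |
| 18 | 0 | (9,4,4,1,1) |
| 19 | 0 | (4,4,4,4,4) |
| 20 | 0 | (9,4,4,4) |
| 21 | 0 | (9,4,4,4,1) |

In each row $\frac15\le\sum n_i^2/n^2<\frac13$. Therefore

$$\frac vB=\frac34\Big(1-\frac{\sum n_i^2}{n^2}\Big)\in\Big(\frac12,\frac35\Big].$$

In particular $v>2/3$. Also $u\le S/((n-2)(n-3))\le2(1-v)$. So $u+v<4/3<B$, and $c>0$. Finally, $12/n\le1$ and $s\le7$ in this range, which gives

$$a\le12+\frac{2(u+c)}B=14-\frac{2v}B<13.$$

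Thus (a) and (c) hold, and all the spaces in (1) are of general type.

Every $\ell\ge2$ has a prime factor, and every $\ell\ge3$ is divisible by $3$, by $4$, or by a prime at least $5$. The Main Theorem now follows from (1) and the results recalled in §1, since a finite cover of a variety of general type is of general type. ∎
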